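\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fN}{\mathfrak N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\bA}{\mathbf A}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bg}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Bateman--Horn beyond the height]{Bateman--Horn statistics for almost all polynomials, beyond the height}
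\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the primes satisfy the Bateman--Horn asymptotic for almost all tuples of integer polynomials of height at most $H$ and given degrees (each at least two), for all $x$ from $H^\eps$ up to $H^{1+\delta}$. Here $\delta>0$ depends only on the degrees. In degree $d$ the previous range was $x\le H^c$ with $c<5/(19d)$. We prove the polynomial Chowla conjecture for almost all tuples in the same range. Once $x$ is much larger than $H$, the values at each point form a sparse set of integers with restricted digits. The new ingredient is a spectral gap for the operation of reading the digits of an integer in a different base.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\mathbf f=(f_1,\dots,f_k)$ be a tuple of integer polynomials. Write $\nu_p$ for the number of roots of $f_1\cdots f_k$ modulo a prime $p$, and put
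\[
\fS(\mathbf f)=\prod_p\Big(1-\frac{\nu_p}p\Big)\Big(1-\frac1p\Big)^{-k}.
\]
One calls $\mathbf f$ \emph{admissible} when $\nu_p<p$ for all $p$. Let $\Lambda'(N)=\log|N|$ if $|N|$ is prime, and $\Lambda'(N)=0$ otherwise. Extend the M\"obius function to $\Z$ by $\mu(-N)=\mu(N)$ and $\mu(0)=0$.

\begin{conjecture}[Bateman--Horn \cite{BH}]
If $\mathbf f$ is an admissible tuple of distinct irreducible polynomials with positive leading coefficients, then
\[
\sum_{n\le x}\Lambda'(f_1(n))\cdots\Lambda'(f_k(n))\sim\fS(\mathbf f)\,x\qquad(x\to\infty).
\]
\end{conjecture}

The companion conjecture of Chowla predicts that the same sum with $\mu$ in place of $\Lambda'$ is $o(x)$. Neither statement is known for any irreducible polynomial of degree greater than one, and this has led to two kinds of substitute.

In the first, the polynomials are fixed and the primes are replaced by a random set. Building on the models of Granville \cite{Gr} and of Banks, Ford and Tao \cite{BFT}, Banks and Ford \cite{BF} constructed random sets that almost surely satisfy the conjecture for every tuple.

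In the second, the primes are kept and the polynomials are random. Let $\cP_d(H)$ be the set of polynomials of degree $d$ whose integer coefficients satisfy
\[
1\le a_d\le H,\qquad |a_0|,\dots,|a_{d-1}|\le H.
\]
The strength of a result is then measured by how large $x$ may be in terms of $H$. Skorobogatov and Sofos \cite{SS} obtained the asymptotic for almost all tuples when $x$ is a power of $\log H$. Finer statistics are studied by Kravitz, Woo and Xu \cite{KWX} and by Bortolussi \cite{Bo}. The longest range known to us for general $d$ is due to Browning, Sofos and Ter\"av\"ainen \cite{BST}, who treat both conjectures for $x\asymp H^c$ with $c<5/(19d)$. (They also allow some of the coefficients to be fixed.)

We replace this exponent by one that exceeds $1$ in every degree.

\begin{theorem}\label{thm:main}
Fix $k\ge1$ and $d_1,\dots,d_k\ge2$. There is a number $\delta>0$ for which the following holds, for any fixed $\eps,B>0$. Apart from a proportion $O((\log H)^{-B})$, all tuples $\mathbf f\in\cP_{d_1}(H)\times\dots\times\cP_{d_k}(H)$ consist of distinct polynomials irreducible over $\Q$, and satisfy
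\begin{align}
\sum_{n\le x}\Lambda'(f_1(n))\cdots\Lambda'(f_k(n))&=\fS(\mathbf f)\,x+O\big(x(\log H)^{-B}\big),\label{eq:BH}\\
\sum_{n\le x}\mu(f_1(n))\cdots\mu(f_k(n))&\ll x(\log H)^{-B}\label{eq:Chowla}
\end{align}
for every $x$ with $H^\eps\le x\le H^{1+\delta}$.
\end{theorem}

\textbf{Remark.} The proof shows that $\fS(\mathbf f)\gg(\log H)^{-d_1-\dots-d_k}$ for the admissible tuples outside the exceptional set, so \eqref{eq:BH} is a true asymptotic for them. In particular, almost every admissible polynomial of height $H$ takes at least $H^{1+\delta/2}$ prime values. We have not computed $\delta$.

\subsection{The height barrier}
The natural way to prove such a result is to expand a mean square. One must then estimate
\begin{equation}\label{eq:pair}
\sum_{f\in\cP_d(H)}F(f(m))\overline{F(f(n))}
\end{equation}
for an arithmetic function $F$ and for $m,n\le x$. While $n$ is much smaller than $H$, many polynomials share each value $f(n)$, and cancellation can be found for each pair $(m,n)$ separately.

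For $n>2H$ this is no longer so. The coefficients of $f$ are now the signed digits of $f(n)$ in base $n$. Hence $f(n)$ determines $f(m)$, and the values $f(n)$ form a set of density about $(H/n)^d$. For a given pair $(m,n)$, the sum \eqref{eq:pair} correlates $F$ with its composition with a change of base, and for general $F$ there is no reason for it to be small. Any cancellation has to come from the interaction of many different bases.

For the thinner family $n^2+h$ with $h\le H$, which our theorem does not cover, a barrier also appears at $x=H$. Baier and Zhao \cite{BZ} reached $x\le H^{1-\eps}$. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} recently used Type I and Type II sums to obtain the asymptotic for $x\le H^{1+o(1)}$ and a lower bound for $x\le H^{5/4}$.

\subsection{Our method}
As in \cite{BST}, we prove a statement about an arbitrary bounded function. Put
\[
X=(d+1)H(2x)^d,\qquad h=X^{0.334},
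\]
so that $|f(n)|\le X$ for $f\in\cP_d(H)$ and $1\le n\le2x$. For $F:\Z\to\mathbb C$ supported in $[-X,X]$, define
\[
\Delta(F;R)=\max_{q\le R}\ \max_{a}\ \frac1{hX}\int_\R\bigg|\sum_{\substack{u<N\le u+h\\N\equiv a\ (\mathrm{mod}\ q)}}F(N)\bigg|\,du .
\]

\begin{theorem}\label{thm:general}
For each $d\ge2$ there is a number $\delta>0$ with the following property. Let $1\le x\le H^{1+\delta}$ and $1\le R\le x^\delta$. If $F$ is supported in $[-X,X]$, $|F|\le1$ and $|b_n|\le1$, then
\begin{equation}\label{eq:general}
\sum_{f\in\cP_d(H)}\bigg|\sum_{x<n\le2x}b_nF(f(n))\bigg|^2\ll_d H^{d+1}x^2\big(R^{-1/4}+R^2\Delta(F;R)^{1/2}\big).
\end{equation}
\end{theorem}

Thus \emph{every} set that is distributed like the primes in arithmetic progressions, in almost all short intervals, has Bateman--Horn statistics for almost all polynomials. Theorem~\ref{thm:general} is false for $\delta>1/(d-1)$; see \S\ref{sec:remarks}. For large $d$ our exponent is therefore asymptotically the best possible in this generality.

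The main work concerns $x$ close to $H$. There we show that the operator in \eqref{eq:general} saves a power of $x$ on minor arcs (Proposition~\ref{prop:minor}), which more than pays for the sparsity $(H/x)^d$. We use the trace method, familiar from the work of Sarnak and Xue \cite{SX} and of Bourgain and Gamburd \cite{BG}. It leads to closed chains
\[
f_1(m_1)\approx f_2(n_2),\quad f_2(m_2)\approx f_3(n_3),\quad\dots,\quad f_r(m_r)\approx f_1(n_1).
\]
The difference of two chains with the same bases is a chain of lower degree. From this we deduce that, for nearly all choices of bases, the chains fall into very few one-parameter families. We then find cancellation inside each family. This comparison of neighbouring chains is in the spirit of Dolgopyat's argument \cite{Do} for skew products.

\section{Preliminaries}

\subsection{Analytic tools}
The first lemma is our only input on the primes, apart from the completion of the singular series.

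\begin{lemma}\label{lem:short}
Fix $B>0$. If $Y^{0.334}\le h\le Y^{0.9}$ and $q\le(\log Y)^B$, then for all $a$,
\[
\int_Y^{2Y}\bigg|\sum_{\substack{u<N\le u+h\\N\equiv a\ (\mathrm{mod}\ q)}}\Lambda'(N)-\one_{(a,q)=1}\frac h{\varphi(q)}\bigg|\,du\ll_B\frac{hY}{(\log Y)^B}.
\]
The same bound holds with $\mu$ in place of $\Lambda'$ and no main term.
\end{lemma}

The first statement is contained in the main theorem of \cite{Ko}, which allows $h\ge Y^{1/6+\eps}$. The second follows from \cite[Corollary 1.2]{MRSTT} on detecting the congruence by additive characters.

Next is the fundamental lemma of the sieve \cite[Theorem 2.5]{HR}.

\begin{lemma}\label{lem:FL}
Fix $K$. For each prime $p\le z$, remove $\nu_p\le\min(p-1,K)$ residue classes modulo $p$ from an interval of length $Y\ge z$. The number of integers remaining is
\[
Y\prod_{p\le z}\Big(1-\frac{\nu_p}p\Big)\Big(1+O_K\big(e^{-\log Y/\log z}+e^{-\sqrt{\log Y}}\big)\Big).
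\]
\end{lemma}

The following theorem of Lemke Oliver, Thorner and Zaman \cite{LOTZ} is used only to pass from a truncated singular series to $\fS(\mathbf f)$. Here $\pi_K$ counts prime ideals by norm.

\begin{lemma}\label{lem:LOTZ}
Fix $d\ge2$ and $\eps>0$. There are $c,C>0$ such that all but $O(D^\eps)$ of the $S_d$-fields $K$ of degree $d$ and absolute discriminant at most $D$ satisfy
\[
\pi_K(y)-\pi(y)\ll y\,e^{-c\sqrt{\log y}}\qquad(y\ge(\log D)^C).
\]
\end{lemma}

We also need two facts about a real function $\vartheta$ on an interval $I$ of length at most $Y$, where $Y\ge1$. If $|\vartheta'|\asymp\lambda$ and $0<\eta\le1$, then by considering each integer near the range of $\vartheta$ we get
\begin{equation}\label{eq:count}
\#\{n\in I:\|\vartheta(n)\|\le\eta\}\ll(1+\lambda Y)(1+\eta/\lambda).
\end{equation}
If $|\vartheta'''|\asymp\lambda$, then van der Corput's test \cite[Theorem 5.11]{Ti} gives
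\begin{equation}\label{eq:vdC}
\sum_{n\in I}e(\vartheta(n))\ll Y\lambda^{1/6}+Y^{1/2}\lambda^{-1/6}.
\end{equation}

\subsection{Setup and notation}
As usual $e(t)=e^{2\pi it}$, $\|t\|$ is the distance from $t$ to $\Z$, and $n\sim x$ means $x<n\le2x$. Implied constants may depend on $d$ and on any parameter described as fixed. In proving Theorem~\ref{thm:general} we may assume that $R$, and hence $x$, is large. We write
\[
S_F(f)=\sum_{n\sim x}b_nF(f(n)),
\]
where the weights are always arbitrary subject to $|b_n|\le1$. The Fourier transform $\widehat F$ is taken on $\Z$ or on $\R$, according to the domain of $F$.

Fix a smooth $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$. Fix also an even Schwartz function $w\ge\one_{[-2,2]}$ whose transform $\psi=\widehat w$ is supported in $[-1,1]$. By Poisson summation,
\begin{equation}\label{eq:poisson}
\sum_{a\in\Z}w(a/Y)e(a\theta)\ll Y\,\one_{\|\theta\|\le1/Y}\qquad(Y\ge1).
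\end{equation}
Let $\fN$ be the union of the arcs $|\theta-a/q|\le1/(2h)$ with $q\le R$. For $F$ as in Theorem~\ref{thm:general}, Gallagher's lemma \cite[Lemma 1]{Ga} gives
\begin{equation}\label{eq:gallagher}
\int_{\fN}|\widehat F|^2\ll\sum_{q\le R}\sum_{a=1}^q\frac1{h^2}\int_\R\bigg|\sum_{u<N\le u+h}F(N)e(aN/q)\bigg|^2du\ll R^3X\Delta(F;R).
\end{equation}

\section{Below the height}\label{sec:below}

\begin{proposition}\label{prop:below}
The bound \eqref{eq:general} holds if $R\le x^{1/10}$ and $H\ge xR$.
\end{proposition}

\begin{proof}
Insert the majorant $\prod_lw(a_l/H)$, expand the square and apply \eqref{eq:poisson}. By symmetry,
\[
\sum_f|S_F(f)|^2\ll H^{d+1}\sum_{m,n\sim x}\int_0^1|\widehat F(\theta)|^2\operatorname{meas}\Big\{\theta':\|\theta n^l-\theta'm^l\|\le\frac1H\ \ (0\le l\le d)\Big\}\,d\theta .
\]
The difference $\beta\in[-\frac12,\frac12]$ of two values of $\theta'$ has $\|\beta m^l\|\le2/H$. Since $4x/H<\frac12$, induction on $l$ gives $|\beta|m^d\le2/H$. So the measure is $O(1/X)$. Comparing consecutive values of $l$, we see that it vanishes unless
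\begin{equation}\label{eq:E}
\|\theta n^l(n-m)\|\le\eta:=3x/H\qquad(0\le l<d).
\end{equation}

Put $\tau=R^{-1/4}$, so that $\eta\le3\tau^4$ and $x^{-1/2}\le\tau^2$. Suppose that \eqref{eq:E} holds for at least $\tau x^2$ pairs $(m,n)$. We claim that $\theta\in\fN$.

We have $\|\theta t\|\le\eta$ for $\gg\tau x$ integers $1\le t\le x$. Write $q\theta=a+\beta$ with $(a,q)=1$, $q\le x^{1/2}$ and $|\beta|\le x^{-1/2}$. The number of such $t$ is $O((x/q+1)(1+q\eta))$, whence $q\ll1/\tau$.

Now \eqref{eq:count} has the following consequence. If $|\vartheta'|\asymp\lambda\ll\tau^2$ on an interval of length $x$, and $\|\vartheta\|\le q\eta$ at $\gg\tau x$ of its integers, then $\lambda\ll\eta/(\tau^2x)$. Taking $\vartheta(t)=\beta t$ gives $|\beta|x\ll\eta\tau^{-2}\ll\tau^2$. Next fix $t$ with $\tau x\ll|t|\le x$ such that \eqref{eq:E} holds with $n-m=t$ for $\gg\tau x$ values of $n$. Taking $\vartheta(n)=\beta tn^l$ for $l=1,\dots,d-1$ in turn gives $|\beta t|x^l\ll\eta\tau^{-2}$. Hence $\beta\ll\tau^{-3}x/X$. As $x\le X^{1/3}$, the claim follows.

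By Parseval's identity and \eqref{eq:gallagher}, the sum is $O(H^{d+1}x^2(\tau+R^3\Delta(F;R)))$. Together with the trivial bound, this gives \eqref{eq:general}.
\end{proof}

\section{Beyond the height}\label{sec:beyond}

In this section $\delta>0$ is small, $U=x^\delta$, and
\begin{equation}\label{eq:range}
x/U\le A,H\le xU .
\end{equation}
We let $\cP$ be the set of integer polynomials of degree $d$ with $a_d\sim A$ and $|a_l|\le H$ for $l<d$. For $f\in\cP$ and $n\sim x$ we have
\[
f(n)=a_dn^d\big(1+O(U^2/x)\big)\asymp X_0:=Ax^d .
\]
We write $Y\la Z$, or $Y=O^*(Z)$, if $Y\ll U^CZ$. The exponent $C$ may depend on the other fixed parameters but never on $\delta$, which is always chosen last. The letter $V$ denotes $U^C$ for some such $C\ge1$, as large as we please.

Given $0<\kappa\le\frac12$, we define the sets of frequencies
\begin{align*}
\Omega_0&=\{|\omega|\le\tfrac12:\ \|q\omega\|\ge x^{\kappa-1}\text{ for all }1\le q\le x^\kappa\},\\
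\Omega_j&=\{x^{\kappa-1}\le|\omega|\le U\}\qquad(1\le j\le d-2),\\
\Omega_{d-1}&=\{x^{-1/100}\le|\omega|\le U\}.
\end{align*}

\subsection{Two counting lemmas}
Fix a large integer $r$. We consider pairs $(\bA,\bt)\in\Z^r\times\Z^r$ with $A_i\sim A$ and $|t_i|\le x$; there are $O^*(x^{2r})$ of them. Put $\alpha_i=(A_i/A)^{1/d}$, so that $1\le\alpha_i^l\le2$ for $0\le l\le d$.

For $1\le l\le d-1$ and $\bu\in\Z^r$, set
\[
\sigma_i(\bu)=\alpha_i^{-l}u_i-\alpha_1^{-l}u_1,\qquad
\cT_l=\{\bu\in\Z^r:\ |u_1|\le Vx,\ |\sigma_i(\bu)|\le V\text{ for all }i\}.
\]
Then $|\cT_l|\la x$. Let $C_l(\bA,\bt)$ be the number of $\bu\in\cT_l$ such that
\begin{equation}\label{eq:Cl}
\Big|\sum_i\sigma_i(\bu)\alpha_it_i\Big|\le V .
\end{equation}

\begin{lemma}\label{lem:few}
Fix $0<\eps<1$. If $r$ is large enough and $\delta$ is small enough, then $C_l(\bA,\bt)\le x^\eps$ for all but $O(x^{2r-2d-2})$ pairs $(\bA,\bt)$.
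\end{lemma}

\begin{proof}
Put $s=\lceil(4d+8)/\eps\rceil$ and $\eta=x^{-\eps/(4s)}$. Call $\bA$ \emph{degenerate} if some nonzero $\bu\in\Z^r$ has $|u_1|\le\eta x$ and $|\sigma_i(\bu)|\le\eta$ for all $i$. In that case $u_1\ne0$, and $\gamma=\alpha_1^{-l}u_1$ satisfies
\[
\tfrac12\le|\gamma|\le\eta x,\qquad\|\gamma(A_i/A)^{l/d}\|\le2\eta\quad(i\ge2).
\]
Given $A_1$ and $u_1$, the bound \eqref{eq:count} leaves $O^*(\eta x)$ choices for each $A_i$. Thus $O^*(x^{2r+1}\eta^{r-1})$ pairs have $\bA$ degenerate, which is acceptable for large $r$.

Fix a nondegenerate $\bA$, and write $\sigma(\bu)=(\sigma_i(\bu))_i\in\R^r$. The points $(u_1/x,\sigma(\bu))$ with $\bu\in\cT_l$ are $\eta$-separated. So for any subspace of dimension less than $s$, the number of $\bu\in\cT_l$ with $\sigma(\bu)$ within $\eta$ of that subspace is $O((V/\eta)^s)=O^*(x^{\eps/4})$.

Call $(\bu^{(1)},\dots,\bu^{(s)})\in\cT_l^s$ \emph{spread} if each $\sigma(\bu^{(\nu)})$ lies at distance at least $\eta$ from the span of its predecessors. If $C_l(\bA,\bt)>x^\eps$, then choosing one vector at a time produces at least $(x^\eps/2)^s$ spread tuples of solutions to \eqref{eq:Cl}.

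On the other hand, for a spread tuple the $s\times r$ matrix $(\sigma_i(\bu^{(\nu)})\alpha_i)$ has entries $O(V)$, and by the Cauchy--Binet formula it has an $s\times s$ minor of size $\gg\eta^s$. Fix the $t_i$ outside this minor. A volume argument shows that $O^*(\eta^{-s})$ choices of the remaining $t_i$ satisfy all $s$ inequalities \eqref{eq:Cl}. There are $O^*(x^s)$ tuples in all, so the number of $\bt$ with $C_l(\bA,\bt)>x^\eps$ is
\[
\la x^s\cdot x^{r-s}\eta^{-s}\cdot x^{-\eps s}\le x^{r-2d-3}.
\]
Summing over $\bA$ completes the proof.
\end{proof}

Now let $0\le j\le d-2$ and $\omega\in\Omega_j$. We say that $(\bA,\bt)$ is \emph{closed} if $|\sum_i\alpha_it_i|\le V/x$. A closed pair is \emph{resonant} if, for some $\mathbf p\in\Z^r$, the numbers $y_i=\omega\alpha_i^{-j}t_i-p_i$ satisfy
\[
|y_i|\le V\quad(1\le i\le r),\qquad\Big|\sum_i\alpha_i^{j+1}y_i\Big|\le x^{-\kappa/4}.
\]

\begin{lemma}\label{lem:resonant}
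Fix $0<\eps\le\kappa/4$ and $r\ge3/\eps$, and let $\delta$ be small. There are $O^*(x^{2r-2+\eps})$ closed pairs and $O^*(x^{2r-2+\eps-\kappa/4})$ resonant pairs.
\end{lemma}

\begin{proof}
For $1/r\le T\le x^{\kappa/4}$, let $\mathcal N(T)$ count the triples $(\bA,\bt,\mathbf p)$ with
\[
\Big|\sum_i\alpha_it_i\Big|\le x^{\eps-1},\qquad|y_i|\le V,\qquad\Big|\sum_i\alpha_i^{j+1}y_i\Big|\le\frac1T .
\]
Every closed pair contributes to $\mathcal N(1/r)$, since we may take $|y_i|\le\frac12$. It therefore suffices to show that $\mathcal N(T)\la x^{2r-2+\eps}/T$.

Majorizing each condition by $w$ and applying Fourier inversion, we get
\begin{equation}\label{eq:NT}
\mathcal N(T)\ll\frac{x^{\eps-1}}T\int_{|\lambda|\le x^{1-\eps}}\int_{|\tau|\le T}|E(\lambda,\tau)|^r\,d\tau\,d\lambda ,
\end{equation}
where, with $\alpha=(a/A)^{1/d}$ and $y=\omega\alpha^{-j}t-p$,
\[
E(\lambda,\tau)=\sum_{a\sim A}\sum_{t,p\in\Z}w(t/x)\,w(y/V)\,e(\lambda\alpha t+\tau\alpha^{j+1}y).
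\]
By Poisson summation, the sum over $p$ of the factors involving $y$ equals
\[
V\psi\big(V(q-\tau\alpha^{j+1})\big)\,e(q\omega\alpha^{-j}t),
\]
where $q=q(a)$ is an integer nearest to $\tau\alpha^{j+1}$. Then \eqref{eq:poisson} gives
\[
E(\lambda,\tau)\ll Vx\,\#\{a\sim A:\|\vartheta_{q(a)}(\alpha)\|\le1/x\},\qquad\vartheta_q(\alpha)=\lambda\alpha+q\omega\alpha^{-j}.
\]

The function $q(a)$ is monotone, with $|q|\le2T+1$, and each $\vartheta_q$ has at most two monotone pieces. So the real numbers $a$ satisfying the last condition form $O^*(|\lambda|+T^2+1)=O^*(x^{1-\eps})$ intervals. Hence
\[
E(\lambda,\tau)\la x^2\Big(x^{-\eps}+\sum_q\mathfrak m_q\Big),\qquad\mathfrak m_q=\operatorname{meas}\{\alpha\in[1,2]:\|\vartheta_q(\alpha)\|\le1/x\},
\]
where $q$ runs over the values of $q(a)$. The value $q=0$ occurs only if $|\tau|\le1$.

If $j=0$ or $|\lambda|\ge2d|q\omega|$, then $|\vartheta_q'|\asymp|\lambda|$, and so
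\begin{equation}\label{eq:mq}
\mathfrak m_q\ll x^{-1}+(1+x|\lambda|)^{-1}.
\end{equation}
This covers $q=0$. For $q\ne0$ we claim that $\mathfrak m_q\la x^{-\kappa/2}$. There are three cases.
\begin{itemize}
\item If $j=0$, then $\|q\omega\|\ge x^{\kappa-1}$. So $\mathfrak m_q=0$ unless $|\lambda|\ge x^{\kappa-1}/4$, and then \eqref{eq:mq} suffices.
\item If $j\ge1$ and $|\lambda|\ge2d|q\omega|$, then $|\lambda|\ge x^{\kappa-1}$ and \eqref{eq:mq} again suffices.
\item Otherwise $|\vartheta_q''|\asymp|q\omega|$ and $\vartheta_q\ll|q\omega|$. Thus $\mathfrak m_q\ll(1+|q\omega|)(x|q\omega|)^{-1/2}$, and the claim holds because $x^{\kappa-1}\le|q\omega|\la x^{1/8}$.
\end{itemize}
Since $Tx^{-\kappa/2}\le x^{-\eps}$, we conclude that
\[
E(\lambda,\tau)\la x^2\Big(x^{-\eps}+\frac{\one_{|\tau|\le1}}{1+x|\lambda|}\Big).
\]
The integral in \eqref{eq:NT} is therefore $O^*(x^{2r}(x^{2-\eps r}+x^{-1}))=O^*(x^{2r-1})$.
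\end{proof}

\subsection{A single band of frequencies}
For $0\le j\le d-1$ define
\[
\Phi_j(N)=\frac d{d-j}\,\frac{X_0}{x^j}\Big(\frac N{X_0}\Big)^{1-j/d},\qquad\text{so that}\quad\Phi_j'(N)=x^{-j}(N/X_0)^{-j/d}.
\]
The point of this change of variable is that $\partial\Phi_j(f(n))/\partial a_j$ is almost independent of $n$. Note that $\Phi_0(N)=N$.

\begin{proposition}\label{prop:band}
Fix $0\le j\le d-1$ and $0<\kappa\le\frac12$. There is a number $c>0$ such that, for all sufficiently small $\delta$, every $G\in L^2(\R)$ with $\widehat G$ supported in $\Omega_j$ satisfies
\[
\sum_{f\in\cP}|S_{G\circ\Phi_j}(f)|^2\ll x^{j+2-c}\|G\|_2^2 .
\]
\end{proposition}

\begin{proof}
Write $\Phi=\Phi_j$ and $\alpha=(a_d/A)^{1/d}$.

\medskip
\emph{Step 1: reduction to a matrix.}
Cut $\R$ into intervals $J$ of length $1/x$, and write $G=\sum_JG_J$ with $\widehat G_J=\widehat G\one_J$. Replace the condition $|a_j|\le H$ by the weight $\chi(a_j/H)$.

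As a function of $a_j$, the quantity $\Phi(f(n))-\alpha^{-j}a_j$ has $\nu$th derivative $O_\nu((U^2/x)^\nu)$ for each $\nu\ge1$. For $|\omega|,|\omega'|\le U$ and any fixed $B$, Poisson summation therefore gives
\[
\sum_{a_j}\chi(a_j/H)\,e\big(\omega\Phi(f(m))-\omega'\Phi(f(n))\big)\ll x^{-B}\qquad\text{unless}\quad\|(\omega-\omega')\alpha^{-j}\|\le U^4/x .
\]
So, once the other coefficients are fixed, each $J$ interacts with only $O^*(1)$ intervals $J'$.

There are $O^*(x^{j+1})$ choices of $a_0,\dots,a_j$ in $[-2H,2H]$. Fix one, and let $\mathcal F$ be the set of $f$ with these coefficients, with $a_d\sim A$, and with $|a_l|\le H$ for $j<l<d$. Fix also $J$ and a point $\omega\in J\cap\Omega_j$. It suffices to show that
\begin{equation}\label{eq:goal}
\sum_{f\in\mathcal F}|S_{G_J\circ\Phi}(f)|^2\la x^{1-2c}\|G_J\|_2^2 .
\end{equation}
For any complex numbers $\xi_f$, the Cauchy--Schwarz inequality gives
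\begin{align*}
\Big|\sum_f\xi_fS_{G_J\circ\Phi}(f)\Big|^2&\le\|G_J\|_2^2\int_\R w(x(\omega'-\omega))\Big|\sum_{f,n}\xi_fb_ne(\omega'\Phi(f(n)))\Big|^2d\omega'\\
&=\|G_J\|_2^2\sum_{f,f'}\xi_f\overline{\xi_{f'}}M(f,f'),
\end{align*}
where $M$ is the positive semidefinite matrix
\[
M(f,f')=\frac1x\sum_{m,n\sim x}b_m\overline{b_n}\,\psi(D/x)\,e(\omega D),\qquad D=\Phi(f(m))-\Phi(f'(n)).
\]
By duality, \eqref{eq:goal} follows from $\|M\|\la x^{1-2c}$. We use $\|M\|^r\le\tr M^r$. Steps 2--4 treat $j\le d-2$, and Step 5 treats $j=d-1$.

\medskip
\emph{Step 2: the geometry of chains.}
With indices taken modulo $r$, we have
\begin{equation}\label{eq:trace}
x^r\tr M^r\le\sum_{\mathbf m,\mathbf n}\bigg|\sum_{f_1,\dots,f_r\in\mathcal F}\ \prod_i\psi(D_i/x)\,e(\omega D_i)\bigg|,
\end{equation}
where $D_i=\Phi(f_i(m_i))-\Phi(f_{i+1}(n_{i+1}))$. Call $(f_i)$ a \emph{chain} if $|D_i|\le x$ for all $i$. Only chains contribute, and they satisfy
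\begin{equation}\label{eq:chain}
f_i(m_i)-f_{i+1}(n_{i+1})\ll x^{j+1}.
\end{equation}
Let $A_i$ be the leading coefficient of $f_i$, and put $t_i=m_i-n_i$. For $n\sim x$,
\begin{equation}\label{eq:rho}
\rho_i(n):=(f_i(n)/A)^{1/d}=\alpha_in+\beta_i+O^*(1/x),
\end{equation}
where $\beta_i\la1$ does not depend on $n$. As $j\le d-2$, \eqref{eq:chain} gives
\begin{equation}\label{eq:rhochain}
\rho_i(m_i)-\rho_{i+1}(n_{i+1})\la1/x .
\end{equation}
Summing over $i$ shows that $(\bA,\bt)$ is closed. We also get
\begin{equation}\label{eq:link}
\alpha_im_i-\alpha_{i+1}n_{i+1}\la1 .
\end{equation}
In particular, each pair $(\bA,\bt)$ arises from $O^*(x)$ choices of $(\mathbf m,\mathbf n)$, since $n_1$ determines the other bases up to $O^*(1)$ possibilities.

Fix $\mathbf m$, $\mathbf n$ and $\bA$. Suppose that two chains $(f_i)$ and $(f_i')$ have the same coefficients in all degrees above $l$, where $j+1\le l\le d-1$. Put $P_i=f_i'-f_i$, and let $u_i$ be its coefficient of degree $l$. The $P_i$ also satisfy \eqref{eq:chain}, so
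\[
u_im_i^l-u_{i+1}n_{i+1}^l\la x^l .
\]
With \eqref{eq:link} this gives $\alpha_i^{-l}u_i-\alpha_{i+1}^{-l}u_{i+1}\la1$, and hence
\begin{equation}\label{eq:tube}
\bu\in\cT_l .
\end{equation}

If $l\ge j+2$, we can say more. Consider $\gamma_i(n)=P_i(n)\rho_i(n)^{1-l}$, which is $O^*(x^2)$. By \eqref{eq:chain} and \eqref{eq:rhochain},
\[
\gamma_i(m_i)-\gamma_{i+1}(n_{i+1})\la1 .
\]
By \eqref{eq:rho}, $\gamma_i(n)=\alpha_i^{1-l}u_in+c_i+O^*(1)$ with $c_i$ independent of $n$. Summing over $i$, we obtain
\[
\sum_i\big(\sigma_i(\bu)+\alpha_1^{-l}u_1\big)\alpha_it_i=\sum_i\alpha_i^{1-l}u_it_i\la1 .
\]
Since $(\bA,\bt)$ is closed and $|u_1|\le2H$, this yields \eqref{eq:Cl}, on enlarging the $V$ of Lemma~\ref{lem:few}. Working down from $l=d-1$, we conclude that the coefficients of a chain in degrees $j+2,\dots,d-1$ can be chosen in at most
\begin{equation}\label{eq:product}
\prod_{l=j+2}^{d-1}C_l(\bA,\bt)
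\end{equation}
ways.

\medskip
\emph{Step 3: cancellation in degree $j+1$.}
Fix these coefficients too. The inner sum in \eqref{eq:trace} becomes a sum $\Sigma$ over the vector $\bu\in[-H,H]^r$ of coefficients of degree $j+1$. By \eqref{eq:tube}, $\Sigma\la x$. We claim that
\begin{equation}\label{eq:Sigma}
\Sigma\la x^{1/2}\qquad\text{if $(\bA,\bt)$ is not resonant.}
\end{equation}

Put $L=x^{1/2}$, and take $l=j+1$ in the definition of $\sigma_i$. By a smooth partition of unity, split $\Sigma$ into $O^*(x/L)$ pieces, in each of which $u_1$ lies in an interval of length $2L$. In each nonempty piece choose a chain $\bu^0$ and write $\bu=\bu^0+\bg$. By \eqref{eq:tube} we may restrict to $\bg\in\cT_{j+1}$ with $|g_1|\le2L$. There are $O^*(L)$ such vectors, and they satisfy $g_i\ll L$.

Again by \eqref{eq:tube}, only $O(1)$ pieces have some $u_i^0$ within $O(L)$ of $\pm H$. These contribute $O^*(L)$. In the other pieces the conditions $|u_i|\le H$ hold automatically.

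By \eqref{eq:rho},
\[
\frac{\partial}{\partial u_i}\Phi(f_i(n))=n^{j+1}\rho_i(n)^{-j}=\alpha_i^{-j}n-j\alpha_i^{-j-1}\beta_i+O^*(1/x).
\]
Also $\sum_iD_i=\sum_i\big(\Phi(f_i(m_i))-\Phi(f_i(n_i))\big)$. Using \eqref{eq:link}, we see that on passing from $\bu^0$ to $\bu^0+\bg$,
\begin{align*}
\sum_iD_i\quad&\text{increases by}\quad\sum_i\alpha_i^{-j}t_ig_i+O^*(L/x),\\
D_i/x\quad&\text{increases by}\quad\frac{\alpha_im_i}x\big(\sigma_i(\bg)-\sigma_{i+1}(\bg)\big)+O^*(L/x).
\end{align*}
Discarding these errors costs $O^*(L^2/x)=O^*(1)$ in each piece. What remains is, up to a factor of modulus one,
\[
\sum_{\bg\in\Z^r}W\big(g_1/L,\sigma_2(\bg),\dots,\sigma_r(\bg)\big)\,e\Big(\omega\sum_i\alpha_i^{-j}t_ig_i\Big),
\]
where $W$ is smooth, supported in a bounded box, and has bounded derivatives.

We have $g_i=\alpha_i^{j+1}(\alpha_1^{-j-1}g_1+\sigma_i(\bg))$. So by Poisson summation, for any fixed $B$, the last sum is
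\[
\ll L\sum_{\mathbf p\in\Z^r}\Big(1+L\Big|\sum_i\alpha_i^{j+1}y_i\Big|\Big)^{-B}\prod_{i\ge2}(1+|y_i|)^{-B},\qquad y_i=\omega\alpha_i^{-j}t_i-p_i .
\]
If the pair is not resonant, then for every $\mathbf p$ either $L|\sum_i\alpha_i^{j+1}y_i|\ge x^{3/8}$, or $|y_i|\gg V$ for some $i\ge2$. The sum is then $O(1)$ when $B$ is large. This proves \eqref{eq:Sigma}.

\medskip
\emph{Step 4: conclusion for $j\le d-2$.}
Take $\eps=\kappa/(8d)$, and take $r$ large enough for Lemmas \ref{lem:few} and \ref{lem:resonant}. For the exceptional pairs of Lemma~\ref{lem:few} we use $C_l\la x$. For all other pairs, \eqref{eq:product} is at most $x^{(d-2)\eps}$. Therefore
\[
x^r\tr M^r\la x\Big(x^{2r-2d-2}\,x^{d-1}+x^{(d-2)\eps}\,x^{2r-2+\eps}\big(x^{1-\kappa/4}+x^{1/2}\big)\Big)\ll x^{2r-\kappa/8}.
\]
Hence $\|M\|\la x^{1-\kappa/(8r)}$, as required.

\medskip
\emph{Step 5: the case $j=d-1$.}
Here $\kappa$ plays no role, and we put $\kappa_0=1/100$. A polynomial $f\in\mathcal F$ is determined by its leading coefficient $a$, and
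\[
\Phi(f(n))=dA^{1-1/d}\,n\,(a+\zeta_n)^{1/d},
\]
where $\zeta_n\la1$ does not depend on $a$. Let $f'$ have leading coefficient $a'$, and put $\alpha'=(a'/A)^{1/d}$. Then
\begin{equation}\label{eq:trace2}
x^2\tr M^2\le\sum_{m,n,m',n'}\bigg|\sum_{a,a'\sim A}\psi(D/x)\psi(D'/x)\,e(\omega(D-D'))\bigg|,
\end{equation}
with $D$ as in Step 1 and $D'=\Phi(f(m'))-\Phi(f'(n'))$.

Put $v=(m/n)^d$. Nonzero terms have $|a'-va|\le V$ and $(m'/n')^d-v\la1/x$. So $O^*(x^3)$ quadruples occur, each with $O^*(x)$ terms. Throughout the strip $|a'-va|\le V$, both $\alpha m-\alpha'n$ and $\alpha m'-\alpha'n'$ are $O^*(1)$.

Put $L=x^{2/5}$, and choose coprime integers $g,g'$ with $1\le g\le L$ and $\eta:=|g'-vg|\le1/L$. By \eqref{eq:count}, for given $n$ the number of $m$ with $\|gv\|\le\eta_0$ for some $g\le g_0$ is $O(g_0^2+xg_0\eta_0)$. Thus, after discarding $O^*(x^{3-\kappa_0})$ quadruples, we may assume that
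\[
g\ge Lx^{-\kappa_0},\qquad\eta\ge x^{-\kappa_0}/L,\qquad|m-m'|\ge x^{1-\kappa_0}.
\]
In the strip,
\[
|ga'-g'a|=|g(a'-va)-(g'-vg)a|\asymp\eta A .
\]
So $|g/a-g'/a'|\asymp\eta/A$, and the integer points lie on $O^*(\eta x)$ segments
\[
(a,a')=(a^0+g\nu,\ a'^0+g'\nu),
\]
with $\nu$ in an interval of length at most $2V/\eta$.

Along such a segment,
\[
\frac{dD}{d\nu}=A\alpha m\Big(\frac ga-\frac{g'}{a'}\Big)+O^*(g)\la\eta x ,
\]
and the same bound holds for $D'$. So the weight in \eqref{eq:trace2} has total variation $O^*(1)$. Moreover,
\[
\frac{d^3(D-D')}{d\nu^3}=\Big(\frac1d-1\Big)\Big(\frac1d-2\Big)A\bigg(\alpha(m-m')\Big(\frac{g^3}{a^3}-\frac{g'^3}{a'^3}\Big)+O^*\Big(\frac{g^3}{x^3}\Big)\bigg).
\]
The error is smaller than the main term by a factor $O^*(x^{2\kappa_0-1/5})$. Hence the third derivative of the phase has order
\[
\lambda=|\omega|\,|m-m'|\,g^2\eta/A^2,\qquad\text{where}\quad x^{-3/5-5\kappa_0}\la\lambda\la x^{-3/5}.
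\]
By \eqref{eq:vdC} and partial summation, the inner sum in \eqref{eq:trace2} is
\[
\la\eta x\big(\eta^{-1}\lambda^{1/6}+\eta^{-1/2}\lambda^{-1/6}\big)\la x^{9/10+\kappa_0}.
\]
Thus $\tr M^2\la x^{2-\kappa_0}$, and the proof is complete.
\end{proof}

\subsection{The minor arcs}
Put $\ell=x^{d-1+1/200}$.

\begin{proposition}\label{prop:minor}
There are $c,\delta>0$ and $0<\kappa\le10^{-4}$, depending only on $d$, with the following property. Assume \eqref{eq:range} and put $Q=x^\kappa$. If $F\in\ell^2(\Z)$ and $\widehat F$ vanishes on the arcs $|\theta-a/q|\le1/\ell$ with $q\le Q$, then
\[
\sum_{f\in\cP}|S_F(f)|^2\ll x^{2-c}\|F\|_2^2 .
\]
\end{proposition}

\begin{proof}
Let $\delta_{d-1}$ be a value of $\delta$ allowed by Proposition~\ref{prop:band} for $j=d-1$. For $j=d-2,\dots,1$ in turn, apply that proposition with $\kappa=\delta_{j+1}/4$, and let $\delta_j$ be an allowed value. We shall take $\delta$ smaller than all the $\delta_j$. Define
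\[
I_{d-1}=[1/\ell,\ x^{1-d+\delta_{d-1}/2}],\qquad I_j=[x^{-j-1+\delta_{j+1}/2},\ x^{-j+\delta_j/2}]\quad(1\le j\le d-2).
\]

Suppose that $F_1\in L^2(\R)$ has its frequencies in $\pm I_j$. Let $\chi_1$ be a fixed smooth function of compact support in $(0,\infty)$ that equals $1$ at all the points $f(n)/X_0$. Define $G$ by $G(\Phi_j(N))=\chi_1(N/X_0)F_1(N)$ for $N>0$, and by zero elsewhere. Then $\|G\|_2^2\ll x^{-j}\|F_1\|_2^2$, and
\[
\widehat G(\omega)=\int\widehat F_1(\theta)\int\chi_1(N/X_0)\Phi_j'(N)\,e(\theta N-\omega\Phi_j(N))\,dN\,d\theta .
\]
For $\omega\notin\Omega_j$, the phase has derivative $\gg|\theta|+|\omega|x^{-j}$, and $|\theta|X_0\ge x^{1/2}$. Repeated integration by parts gives
\[
\widehat G(\omega)\ll x^{-B}(1+|\omega|)^{-2}\|F_1\|_2
\]
for any fixed $B$. These frequencies are therefore negligible, and Proposition~\ref{prop:band} applies to the rest. Summing over $j$, we find $c_1>0$ such that
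\begin{equation}\label{eq:low}
\sum_{f\in\cP}|S_{F_1}(f)|^2\ll x^{2-c_1}\|F_1\|_2^2\quad\text{if $\widehat F_1$ is supported in }1/\ell\le|\theta|\le x^{\delta_1/2-1}.
\end{equation}

Now put $\kappa=\min(\delta_1/2,\,c_1/10,\,10^{-4})$. The part of $F$ with frequencies in $\Omega_0$ is the restriction to $\Z$ of a function in $L^2(\R)$ with the same transform and norm. It is handled by Proposition~\ref{prop:band} with $j=0$.

The rest of $F$ is a sum of at most $Q^2$ functions $e(aN/q)F_1(N)$, with $q\le Q$, with $F_1$ as in \eqref{eq:low}, and with $\|F_1\|_2\le\|F\|_2$. When $n$ is restricted to a residue class modulo $q$, the factor $e(af(n)/q)$ depends only on $f$. Since \eqref{eq:low} allows arbitrary weights $b_n$, these functions together contribute $O(Q^6x^{2-c_1}\|F\|_2^2)$, which is acceptable.
\end{proof}

\subsection{The major arcs}
Here we cannot afford to lose any power of $U$. We first show that the values of our polynomials are evenly spread. Let $\varrho(N)$ count the pairs $(f,n)$ with $\deg f\le d$, all $|a_l|\le2H$, $n\sim x$ and $f(n)=N$.

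\begin{lemma}\label{lem:spread}
If \eqref{eq:range} holds with $\delta$ small, then $\sum_N\varrho(N)^2\ll H^{2d+2}x^2/X$.
\end{lemma}

\begin{proof}
By \eqref{eq:poisson} and Parseval's identity, the sum is
\[
\ll H^{2d+2}\sum_{m,n\sim x}\operatorname{meas}\big\{|\theta|\le\tfrac12:\ \|\theta m^l\|,\|\theta n^l\|\le1/H\ \ (0\le l\le d)\big\}.
\]
The part with $|\theta|\le1/(Hx^d)$ is acceptable. The measure is always $O^*(1/X)$, because the integer nearest to $\theta n^l$ leaves $O^*(1)$ choices for the integer nearest to $\theta n^{l+1}$.

Suppose that the set contains some $\theta$ with $|\theta|>1/(Hx^d)$. Let $l$ be least with $|\theta|\min(m,n)^l>1/H$, so that $1\le l\le d$. Then $\theta m^l$ and $\theta n^l$ lie within $1/H$ of nonzero integers $p,p'\la1$. Thus $(m/n)^l=p/p'+O^*(1/x)$, which happens for only $O^*(x)$ pairs $(m,n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
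Let $c,\kappa$ be as in Proposition~\ref{prop:minor}. Choose $\delta_0\le\min(10^{-3},c/(4d))$ small enough for that proposition and for Lemma~\ref{lem:spread}, and put $\delta=\min(\delta_0/3,\kappa)$. Then $R\le Q$. By Proposition~\ref{prop:below}, we may assume that $x^{1-\delta}\le H\le x^{1+\delta}$.

For each reduced fraction $a/q$ modulo $1$ with $q\le Q$, define $G_{a/q}:\R\to\mathbb C$ by
\[
\widehat G_{a/q}(\beta)=\widehat F(a/q+\beta)\,\chi(\ell\beta).
\]
This is a smooth average of $F(N)e(-aN/q)$ at scale $\ell$. Hence
\begin{equation}\label{eq:G}
G_{a/q}\ll1,\qquad G_{a/q}'\ll1/\ell,\qquad\sum_{a/q}|G_{a/q}(y)|^2\ll1 .
\end{equation}
The last bound follows from the large sieve on intervals of length $\ell\ge Q^2$. Write $F=F_0+F_1$, where
\[
F_0(N)=\sum_{a/q}e(aN/q)\,G_{a/q}(N).
\]

The polynomials with $a_d\le H/R$ contribute $O(H^{d+1}x^2/R)$ to \eqref{eq:general}. Split the others into dyadic ranges of $a_d$. Proposition~\ref{prop:minor} applies to $F_1$, and $\|F_1\|_2^2\ll X$. So the contribution of $F_1$ is
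\[
\ll x^{2-c}X\log x\ll H^{d+1}x^{2-c}(x/H)^d\log x\ll H^{d+1}x^2/R .
\]

To treat $F_0$, group the polynomials into boxes, in each of which $a_0$ and $a_1$ range over intervals of length $Z=Q^6$ and the other coefficients are fixed. Let $f^*$ be a corner of a box, and let $f(n)=f^*(n)+h_0+h_1n$ belong to it. Since $Zx/\ell\le Q^{-3}$, \eqref{eq:G} gives
\[
G_{a/q}(f(n))=G_{a/q}(f^*(n))+O(Q^{-3}).
\]
Therefore
\[
S_{F_0}(f)=\sum_{a/q}\ \sum_{\nu\bmod q}c_{a/q,\nu}\,e\Big(\frac{a(h_0+h_1\nu)}q\Big)+O(x/Q),
\]
where
\[
|c_{a/q,\nu}|^2\ll\frac xq\sum_{\substack{n\sim x\\n\equiv\nu\ (\mathrm{mod}\ q)}}|G_{a/q}(f^*(n))|^2 .
\]
The points $(a/q,a\nu/q)$ are $Q^{-2}$-separated modulo $\Z^2$. So when we sum $|S_{F_0}(f)|^2$ over the box with the majorant $w(h_0/Z)w(h_1/Z)$, the cross terms vanish by \eqref{eq:poisson}. Replacing $f^*$ by $f$ again and summing over the boxes, we obtain
\[
\sum_f|S_{F_0}(f)|^2\ll x\sum_N\varrho(N)\sum_{a/q}\frac{|G_{a/q}(N)|^2}q+\frac{H^{d+1}x^2}Q .
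\]

By \eqref{eq:G}, the terms with $q>R$ contribute $O(H^{d+1}x^2/R)$. The terms with $q\le R$ contribute at most $x\sum_N\varrho(N)\Gamma(N)$, where $\Gamma=\sum_{q\le R}\sum_a|G_{a/q}|^2\ll1$. Since $d\ge2$ we have $\ell\ge4h$, and so \eqref{eq:gallagher} gives
\[
\sum_N\Gamma(N)^2\ll\sum_N\Gamma(N)\le\int_{\fN}|\widehat F|^2\ll R^3X\Delta(F;R).
\]
By Lemma~\ref{lem:spread} and the Cauchy--Schwarz inequality, these terms contribute
\[
O\big(H^{d+1}x^2R^{3/2}\Delta(F;R)^{1/2}\big).
\]
This proves \eqref{eq:general}.
\end{proof}

\section{The primes}

We compare the primes with the sieve weight that underlies Granville's model \cite{Gr,BF}. Put $\cL=\log H$ and $z=\exp(\cL^{1/2})$, and define
\[
\Lambda^\sharp(N)=\prod_{p\le z}\frac{\one_{p\nmid N}}{1-1/p},\qquad
\fS_z(\mathbf f)=\prod_{p\le z}\Big(1-\frac{\nu_p}p\Big)\Big(1-\frac1p\Big)^{-k}.
\]
By Mertens' theorem, $\fS_z(\mathbf f)\ll\cL^k$ always, and $\fS_z(\mathbf f)\gg\cL^{-d_1-\dots-d_k}$ if $\mathbf f$ is admissible.

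\begin{lemma}\label{lem:series}
Apart from a proportion $O(1/z)$, all tuples consist of pairwise nonproportional polynomials irreducible over $\Q$, and satisfy
\[
\fS(\mathbf f)=\fS_z(\mathbf f)\big(1+O(e^{-c\cL^{1/4}})\big)
\]
for a fixed $c>0$.
\end{lemma}

\begin{proof}
By the quantitative Hilbert irreducibility theorem \cite{Co}, all but a proportion $O(H^{-1/3})$ of $f\in\cP_d(H)$ have Galois group $S_d$. The field $K_f$ generated by a root has discriminant $O(H^{2d-2})$, and this differs from $\disc f$ by a square factor.

For a given nonzero integer $D\ll H^{2d-2}$, the proportion of $f$ with $D\disc f$ a square is $O(H^{-1/3})$. Indeed, for all but $O(H^{d-1})$ choices of $a_1,\dots,a_d$, the discriminant is a squarefree polynomial of degree $d-1$ in $a_0$. By Weil's bound, $a_0$ must then avoid at least $p/3$ classes modulo $p$ for all but $O(\cL)$ primes $p$, and the large sieve applies.

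Lemma~\ref{lem:LOTZ} with a small $\eps$ leaves $O(H^{1/10})$ exceptional fields, so we may assume that no $K_{f_i}$ is exceptional. We may also assume that no two $f_i$ are proportional, and that no prime $p>z$ divides all the coefficients of some $f_i$.

Then $\nu_p\ll1$ for $p>z$. Except for the $O(\cL)$ primes dividing a leading coefficient, a discriminant or a resultant, $\nu_p$ is the total number of prime ideals of norm $p$ in the fields $K_{f_i}$. Hence
\[
\sum_{z<p\le y}(\nu_p-k)\ll y\,e^{-c'\sqrt{\log y}}\qquad(y\ge z)
\]
for some $c'>0$, and partial summation completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta$ be the least of the numbers given by Theorem~\ref{thm:general} for $d_1,\dots,d_k$.

First let $d$ be one of these degrees, and let $H^{\eps/2}\le x\le H^{1+\delta}$. Let $F$ be the restriction of $(\Lambda'-\Lambda^\sharp)/\log X$ to $[-X,X]$, which is bounded by $1$. For $q\le\cL^{O(1)}$ and $|u|\ge X^{1/2}$, Lemma~\ref{lem:FL} gives
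\[
\sum_{\substack{u<N\le u+h\\N\equiv a\ (\mathrm{mod}\ q)}}\Lambda^\sharp(N)=\one_{(a,q)=1}\frac h{\varphi(q)}+O\big(he^{-c\sqrt\cL}\big).
\]
Apply Lemma~\ref{lem:short} in dyadic ranges of $|u|$ between $X^{1/2}$ and $X$, and estimate the other $u$ trivially. We find that $\Delta(F;\cL^{B_1})\ll\cL^{-B_2}$ for any fixed $B_1,B_2$. So Theorem~\ref{thm:general}, with $R$ a large power of $\cL$, shows that
\begin{equation}\label{eq:replace}
\frac1{|\cP_d(H)|}\sum_{f\in\cP_d(H)}\Big|\sum_{n\sim x}b_n(\Lambda'-\Lambda^\sharp)(f(n))\Big|\ll x\cL^{-B_1}
\end{equation}
for any fixed $B_1$, uniformly in the weights.

Now let $H^\eps\le x\le H^{1+\delta}$, and write
\[
\prod_i\Lambda'(f_i(n))-\prod_i\Lambda^\sharp(f_i(n))=\sum_ib_n^{(i)}\,(\Lambda'-\Lambda^\sharp)(f_i(n)),
\]
where
\[
b_n^{(i)}=\prod_{i'<i}\Lambda^\sharp(f_{i'}(n))\prod_{i'>i}\Lambda'(f_{i'}(n)).
\]
The weight $b_n^{(i)}$ is $O(\cL^{k-1})$ and does not depend on $f_i$. We apply \eqref{eq:replace} in dyadic ranges of $n$, estimating the terms with $n\ll x^{1/2}$ trivially. By Lemma~\ref{lem:FL},
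\[
\sum_{n\le x}\prod_i\Lambda^\sharp(f_i(n))=\fS_z(\mathbf f)\,x+O\big(xe^{-c\sqrt\cL}\big);
\]
if $\nu_p=p$ for some $p\le z$, then both the sum and $\fS_z(\mathbf f)$ vanish. It follows that
\begin{equation}\label{eq:error}
\Big|\sum_{n\le x}\prod_i\Lambda'(f_i(n))-\fS_z(\mathbf f)\,x\Big|
\end{equation}
has mean value $O(x\cL^{-B_1})$ over all tuples, for any fixed $B_1$.

Apply Markov's inequality at each of the $O(\cL^{B+k+1})$ points $x=H^\eps(1+\cL^{-B-k})^\nu$ in our range, with $B_1=3B+k+1$. Outside a proportion $O(\cL^{-B})$ of tuples, \eqref{eq:error} is at most $x\cL^{-B}$ at all of these points. Between consecutive points it changes by $O(x\cL^{-B})$. Together with Lemma~\ref{lem:series}, this proves \eqref{eq:BH}.

The proof of \eqref{eq:Chowla} is the same, with $\mu$ in place of $\Lambda'$ and $0$ in place of $\Lambda^\sharp$.
\end{proof}

\section{Remarks on longer ranges}\label{sec:remarks}

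Suppose that $x\ge H^{d/(d-1)+\eps}$. The polynomials in $\cP_d(H)$ take only $O(H^{d+1}x)$ values at the points $n\sim x$, and this is $O(Xx^{-c})$ for some $c>0$. The indicator function $F$ of these values has $\Delta(F;R)\ll x^{-c}$ for every $R$. On the other hand, with $b_n=1$ we have $S_F(f)\gg x$ for every $f$. Thus \eqref{eq:general} fails when $R$ is a small power of $x$.

If $\gamma_d$ denotes the supremum of the exponents $1+\delta$ for which Theorem~\ref{thm:general} holds, we have therefore shown that
\[
1<\gamma_d\le1+\frac1{d-1}.
\]
We expect equality on the right, but cannot prove it. Passing that point for the primes would require more than their distribution in arithmetic progressions, as it does in \cite{GMPP}. The conjecture for an individual polynomial remains untouched by these methods.

\begin{thebibliography}{99}

\bibitem{BZ} \textsc{S.~Baier and L.~Zhao}, \emph{On primes in quadratic progressions}, Int. J. Number Theory \textbf{5} (2009), 1017--1035.

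\bibitem{BF} \textsc{W.~Banks and K.~Ford}, \emph{Sets of integers satisfying Bateman--Horn statistics}, preprint, arXiv:2605.01155.

\bibitem{BFT} \textsc{W.~Banks, K.~Ford and T.~Tao}, \emph{Large prime gaps and probabilistic models}, Invent. Math. \textbf{233} (2023), 1471--1518.

\bibitem{BH} \textsc{P.~T.~Bateman and R.~A.~Horn}, \emph{A heuristic asymptotic formula concerning the distribution of prime numbers}, Math. Comp. \textbf{16} (1962), 363--367.

\bibitem{Bo} \textsc{G.~Bortolussi}, \emph{Worse than square-root cancellation in Bateman--Horn's conjecture}, preprint, arXiv:2604.02287.

\bibitem{BG} \textsc{J.~Bourgain and A.~Gamburd}, \emph{Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$}, Ann. of Math. \textbf{167} (2008), 625--642.

\bibitem{BST} \textsc{T.~Browning, E.~Sofos and J.~Ter\"av\"ainen}, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1}, preprint, arXiv:2212.10373.

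\bibitem{Co} \textsc{S.~D.~Cohen}, \emph{The distribution of Galois groups and Hilbert's irreducibility theorem}, Proc. London Math. Soc. \textbf{43} (1981), 227--250.

\bibitem{Do} \textsc{D.~Dolgopyat}, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. \textbf{130} (2002), 157--205.

\bibitem{Ga} \textsc{P.~X.~Gallagher}, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{Gr} \textsc{A.~Granville}, \emph{Harald Cram\'er and the distribution of prime numbers}, Scand. Actuar. J. (1995), 12--28.

\bibitem{GMPP} \textsc{L.~Grimmelt, J.~Merikoski, M.~Pandey and A.~Pascadi}, \emph{Primes and the M\"obius function over quadratic polynomials}, preprint, arXiv:2610.41356.

\bibitem{HR} \textsc{H.~Halberstam and H.-E.~Richert}, \emph{Sieve Methods}, Academic Press, London, 1974.

\bibitem{Ko} \textsc{D.~Koukoulopoulos}, \emph{Primes in short arithmetic progressions}, Int. J. Number Theory \textbf{11} (2015), 1499--1521.

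\bibitem{KWX} \textsc{N.~Kravitz, K.~Woo and M.~W.~Xu}, \emph{The distribution of prime values of random polynomials}, preprint, arXiv:2512.03292.

\bibitem{LOTZ} \textsc{R.~J.~Lemke Oliver, J.~Thorner and A.~Zaman}, \emph{An approximate form of Artin's holomorphy conjecture and non-vanishing of $L$-functions}, Invent. Math. \textbf{235} (2024), 893--971.

\bibitem{MRSTT} \textsc{K.~Matom\"aki, M.~Radziwi{\l}{\l}, X.~Shao, T.~Tao and J.~Ter\"av\"ainen}, \emph{Higher uniformity of arithmetic functions in short intervals II. Almost all intervals}, arXiv:2411.05770.

\bibitem{SX} \textsc{P.~Sarnak and X.~Xue}, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem{SS} \textsc{A.~Skorobogatov and E.~Sofos}, \emph{Schinzel hypothesis on average and rational points}, Invent. Math. \textbf{231} (2023), 673--739.

\bibitem{Ti} \textsc{E.~C.~Titchmarsh}, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., revised by D.~R.~Heath-Brown, Oxford University Press, 1986.

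\end{thebibliography}

\end{document}
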